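\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\TT{\mathbb{T}}
\def\Int{\operatorname{int}}
\def\diam{\operatorname{diam}}
\title{Mapping the double suspension of a homology sphere quasisymmetrically to the round sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the double suspension of any PL homology sphere of dimension $n-2\geq3$, with its polyhedral metric, is quasisymmetrically equivalent to the round sphere $S^n$. This answers a question of Siebenmann and Sullivan, and it covers the Poincar\'e sphere. The homeomorphism can be chosen H\"older continuous with any exponent smaller than $1/(n-2)$. This threshold is sharp when the homology sphere is not simply connected.

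The proof is a topological construction on the product of a contractible manifold with a circle, which Sullivan's theorem on Lipschitz structures converts into an analytic one.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $H$ be a closed PL manifold of dimension $n-2\geq3$ with the integral homology of a sphere, and let $G=\pi_1(H)$. Let $X=S^1*H$ be the double suspension of $H$, with a polyhedral metric. The basic example is the Poincar\'e sphere, for which $n=5$.

Edwards \cite{Ed} and Cannon \cite{Can} proved that $X$ is homeomorphic to $S^n$. In \cite{SS} Siebenmann and Sullivan observe that, if $G\neq1$, the image of the suspension circle has Hausdorff dimension at least $n-2$. So no homeomorphism $X\to S^n$ is Lipschitz, and they ask whether one can be quasiconformal. The problem and its H\"older variant were taken up in the list of Heinonen and Semmes \cite{HS}.

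The closest later results concern other wild constructions. Semmes \cite{Sem1} and Heinonen and Wu \cite{HW} found decomposition spaces which are homeomorphic, but not quasisymmetric, to Euclidean space. Pankka and Wu \cite{PW} gave both positive and negative results for such spaces. Freedman and Starbird \cite{FS} showed that the Bing involution cannot be made quasiconformal. As far as we know, for no $H$ with $G\neq1$ was $X$ known to be quasisymmetrically, or even bi-H\"older, equivalent to $S^n$.

In this paper we construct, for every $H$ and every $\alpha<1/(n-2)$, a quasisymmetric and $\alpha$-H\"older homeomorphism
\[
h\colon X\longrightarrow S^n ,
\]
see Theorem \ref{main}.

Following Zenobi \cite{Z}, we use Sullivan's theorem \cite{Sul} to make purely topological data accessible to analysis, though we use no index theory. Our product with the circle resembles the one in \cite{Z}, which moves a problem out of a dimension where the tools fail. The manifold $H$ bounds a contractible topological manifold $W$. For $n=5$ Sullivan's theorem does not apply to $W$, but it does apply to $W\times S^1$. The circle plays a second role as well. An essential loop of $H$ bounds no disc, but its product with the circle bounds a $3$-manifold whose infinite cyclic covering is acyclic.

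The image of the suspension circle will be the intersection of nested copies of $W\times S^1$. The difficulty is that their distortion tends to grow from one generation to the next. In Sections \ref{products} and \ref{tubes} we place a long thin copy of $W\times S^1$ arbitrarily close to a fixed set of codimension two, with distortion independent of how close it is. In Section \ref{stability} we remove, along that set, the distortion inherited from the earlier generations. Section \ref{mapping} alternates the two steps.

Several ideas are borrowed. Replacing a codimension two submanifold by a wild set made of small pieces goes back to Antoine, see \cite{DE}. Killing local fundamental groups by long fingers is in the spirit of the Bestvina--Walsh construction used in \cite{BFMW}. The self-embedding of Lemma \ref{head} imitates the Whitehead manifold. Uniform estimates are drawn from compact families of embeddings as in \cite{SS,TV}. The spirals of Section \ref{stability} are those of Nash \cite{Nash}, and iterated corrugations were used to build quasisymmetric maps by David and Toro \cite{DT}.

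We do not answer the following question:
\begin{itemize}
\item is every polyhedron homeomorphic to $S^n$ quasisymmetric to $S^n$?
\end{itemize}

\section{Lipschitz structures and approximation theorems}

We collect the results that will be used. Throughout, $n\geq5$, $m=n-1$ and $\TT=\RR/\ZZ$.

\begin{definition}
An embedding $h$ of metric spaces is quasisymmetric if there is a homeomorphism $\omega$ of $[0,\infty)$ such that $d(x,y)\leq t\,d(x,z)$ implies $d(hx,hy)\leq\omega(t)\,d(hx,hz)$. The dilatation of $h$ at $x$ is
\[
\limsup_{r\to0}\frac{\sup\{d(hx,hy): d(x,y)\leq r\}}{\inf\{d(hx,hy): d(x,y)\geq r\}} .
\]
\end{definition}

\begin{theorem}[\cite{Sul}, {\cite[Section 4]{TV}}]\label{sull}
On a topological $n$-manifold without boundary, a Lipschitz structure given near a closed set extends to the whole manifold. A homeomorphism between Lipschitz $n$-manifolds without boundary, which is locally bi-Lipschitz near a closed set, can be approximated by locally bi-Lipschitz homeomorphisms that agree with it on that set.
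\end{theorem}

\begin{theorem}[{\cite[Theorem 5.1]{EK}}]\label{ek}
Let $O$ be an open subset of a manifold and let $A\subset O$ be compact. To every embedding $u$ of $O$ close enough to the inclusion one can assign a homeomorphism $\hat u$, compactly supported in $O$ and equal to $u$ on $A$. The assignment is continuous and sends the inclusion to the identity. If $u$ is the inclusion on a given open set, $\hat u$ can be taken to be the identity on a given compact subset of it.
\end{theorem}

\begin{theorem}[\cite{CF}]\label{cf}
For every open cover $\mathcal U$ of $\RR^n$ there is an open cover $\mathcal V$ with the following property. A proper homotopy equivalence from an $n$-manifold without boundary to $\RR^n$, whose homotopies have $\mathcal V$-small tracks in $\RR^n$, is $\mathcal U$-close to a homeomorphism.
\end{theorem}

\begin{theorem}[{\cite[Essays I and IV]{KS}}]\label{ks}
Let $u\colon O\to O'$ be a homeomorphism of smooth $n$-manifolds without boundary which is a diffeomorphism near a closed set $A$. There is an obstruction in $[O,A;\mathrm{Top}/\mathrm{O},*]$, natural under restriction to open sets. If it vanishes, $u$ can be approximated by diffeomorphisms equal to $u$ near $A$. The space $\mathrm{Top}/\mathrm{O}$ is simply connected.
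\end{theorem}

By \cite{Ker} and \cite{FQ}, $H$ has a compatible smooth structure for which it bounds a compact contractible $m$-manifold $W$. This manifold is smooth if $m\geq5$ and topological if $m=4$. Moreover $H$ is spin and $H_1(G)=H_2(G)=0$.

Let $C=H\times[0,1]/H\times\{0\}$ be the cone with metric $ds^2+s^2g_H$, and let $C_a=\{s\leq a\}$. Put
\[
Y=C\times\TT,\qquad T_N=W\times\RR/N\ZZ,\qquad T=T_1 .
\]
The circle $s=0$ of $Y$ is called the axis. Up to a bi-Lipschitz homeomorphism $X=(H\times D^2)\cup Y$, and the axis is the suspension circle. By \cite{Can}, $X$ is a topological sphere and $Y$ is a manifold.

Collapsing the complement of a collar in $W$ gives a cell-like map $T\to Y$. So by \cite{Sie} there is a homeomorphism
\[
\theta\colon Y\to T
\]
which is the identity on the boundary. We fix it once and for all.

The space $X$ is an Ahlfors $n$-regular and linearly locally contractible manifold. It therefore satisfies a Poincar\'e inequality \cite{Sem2}, and the theory of Heinonen and Koskela applies.

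\begin{theorem}[\cite{HK}]\label{hk}
A homeomorphism $X\to S^n$ whose dilatation is bounded on $X$ is quasisymmetric.
\end{theorem}

We also use the classical local version \cite[Theorem 11.14]{Hei}. An embedding of a Euclidean $n$-ball in $\RR^n$ with bounded dilatation is quasisymmetric on the concentric ball of half the radius, and $\omega$ depends only on $n$ and on the bound.

\section{The product with the circle}\label{products}

The spaces in this section and the next come with maps to $\TT$. A tilde denotes the induced infinite cyclic covering, and $\Lambda=\ZZ[\ZZ]$.

\subsection{Homology solid tori}

\begin{lemma}\label{tori}
There are disjoint framed circles $\gamma_1,\dots,\gamma_r$ in $H$ that normally generate $G$, and compact $3$-manifolds $Z_i$ properly embedded in $H\times(\frac14,\frac34]\times\TT$, with the following properties.
\begin{itemize}
\item[(a)] The $Z_i$ have disjoint tubular neighbourhoods $Z_i\times\Delta_i$, where $\Delta_i$ is an $(m-2)$-disc. Moreover $\partial Z_i=\gamma_i\times\{\frac34\}\times\TT$, with the framing of $\gamma_i$.
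\item[(b)] $\widetilde Z_i$ is acyclic.
\item[(c)] There is a connected open subset $\Omega$ of $H\times(0,\frac34]\times\TT$, disjoint from all the $Z_i\times\Delta_i$, such that $\pi_1(\Omega)\to G\times\ZZ$ is an isomorphism. It contains $H\times(0,\frac14]\times\TT$ and an open exterior collar of each $\Phi_i:=Z_i\times\delta_i$, where $\delta_i\subset\partial\Delta_i$ is an $(m-3)$-disc.
\end{itemize}
\end{lemma}

\begin{proof}
Choose generators $g_1,\dots,g_r$ of $G$. Write each of them as a product of commutators $\prod_j[a_j,b_j]$. After adding factors $[a,1]$, we may assume that the $a_j$ generate $G$. Thickening bouquets of circles, we get disjoint oriented surfaces $F_i\subset H$ with framed normal bundles. The boundary $\gamma_i$ of $F_i$ is connected and represents $g_i$, and $\pi_1(F_i)\to G$ is onto.

Drop the index $i$, and let $a_j,b_j$ be the standard curves on $F$, framed by $F$. The framed submanifold $F\times\TT$ inherits a spin structure from $H\times\TT$. By giving a full twist to some bands of $F$, we arrange that it extends over $2$-handles attached along the $a_j$ and the $b_j$.

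Since $G$ is perfect and $\pi_1(F)\to G$ is onto, $a_j$ is homologous in $F$ to a loop $a_j'$ which is trivial in $G$. Realize these loops as a link $a'$ in $F\times(0,\frac12)$. Embed $F\times[0,\frac12]$ in $S^3$. Changing crossings and choosing framings, we give $a'$ the same linking matrix as $a=\bigcup a_j\times\{\frac14\}$. This has two consequences.

First, the spin structure extends over $2$-handles attached along $a'$. Indeed, the obstruction for a framed knot is its self-linking number modulo $2$, plus the value on the knot of a fixed class in $H^1(F;\ZZ/2)$.

Second, the surgeries on $a'$ and on $a$ have the same homology, compatibly with the inclusions of the two copies of $F$. For $H_1$ this holds because a class in the link exterior is determined by its image in $H_1(F)$ and its linking numbers with the components. For $H_2$, which is free, it then follows from the Euler characteristic. Now surgery on $a$ produces two handlebodies glued along a disc. Hence $H_2=0$, the $a_j$ of both copies of $F$ vanish in $H_1$, and the $b_j$ of both copies form a basis of $H_1$.

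Construct a link $b'$ in $F\times(\frac12,1)$ in the same way. By the Mayer--Vietoris sequence, surgery on $a'\cup b'$ turns $F\times\TT$ into a manifold with acyclic infinite cyclic covering.

This surgery can be done ambiently. Place the links at the level $s=\frac12$. Their components are null-homotopic in $H\times\TT$. Since $n\geq5$, they bound disjoint embedded discs in $H\times(\frac14,\frac12]\times\TT$. By the spin condition, the framing of each component, completed by the normal framing of $F$, extends over its disc. We obtain disjoint framed $4$-manifolds
\[
V_i=\left(F_i\times[\tfrac12,\tfrac34]\times\TT\right)\cup(2\text{-handles}).
\]
Let $Z_i$ be the closure of $\partial V_i\setminus\{s=\frac34\}$, with corners rounded. It is framed by the outward normal of $V_i$ and the framing of $V_i$. This gives (a) and (b).

Let $\delta_i$ be a small disc around the outward normal direction, and let $\Omega$ be the complement of the sets $V_i\cup(Z_i\times\Delta_i)$. Removing the products $F_i\times[\frac12,\frac34]\times\TT$ does not change the homotopy type. Removing the handles does not change the fundamental group, since their cores have codimension at least three. This gives (c).
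\end{proof}

\subsection{A decomposition of the contractible manifold}

Let $U$ be obtained from $H\times[\frac34,1]$ by attaching $2$-handles along the framed circles $\gamma_i\times\{\frac34\}$. It is simply connected, and its cocores are the discs $\Delta_i$.

\begin{lemma}\label{sheets}
There are a smooth structure on $\Int W$, a smooth ball $D\subset\Int W$, and an embedding $W\setminus\Int D\to U$ which is the identity on $H=H\times\{1\}$, with the following property. The preimage of the cocores is a compact smooth submanifold $S$ of codimension two, with boundary $\Gamma\subset\partial D$. The preimage of thin product neighbourhoods $\Delta_i\times D^2$ of the cocores is a smooth tubular neighbourhood $S\times D^2$.
\end{lemma}

\begin{proof}
Take any ball $D$. Attach $(W\setminus\Int D)\times I$ to $U\times I$ by identifying $H\times I$ with a parallel copy, inside $U\times\{1\}$, of a collar of $H$. The result is a cobordism relative to the boundary. Its upper end contains $W\setminus\Int D$ as a neighbourhood of $H$. The cobordism and both of its ends are simply connected, and $H_*(W\setminus\Int D,H)=0$. So it is an $h$-cobordism, hence a product. This holds smoothly for $m\geq5$, and topologically for $m=4$ by \cite[\S7.1]{FQ}. We get the embedding.

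Make $\partial D$ transverse to the cocores and to their product neighbourhoods, using \cite[\S9.5]{FQ} if $m=4$. For $m\geq5$ we are done. For $m=4$, $S$ is a surface and $\Gamma\times D^2$ is a tame union of solid tori in a $3$-sphere. Hence $D\cup(S\times D^2)$ has a smooth structure of the required kind. Its complement in $\Int W$ is connected and not compact, so the structure extends to $\Int W$ by \cite[\S8.2]{FQ}.
\end{proof}

Consider in $Y$ the union of $H\times[\frac34,1]\times\TT$ and the $Z_i\times\Delta_i$. It is obtained from $U\times\TT$ by replacing the solid torus $D^2\times\TT$ over each point of $\Delta_i$ by $Z_i$. Let $B$ be the closure of the complement, in $Y$, of the part lying over $W\setminus\Int D$. Then
\begin{equation}\label{dec}
Y=\Big(\overline{W\setminus(D\cup S\times D^2)}\times\TT\Big)\ \cup\ (S\times Z)\ \cup\ B ,
\end{equation}
where $Z$ stands for $Z_i$ over $S\cap\Delta_i$. We call the components of $S$ sheets, and the images of the groups $\pi_1(\{y\}\times\widetilde Z)$ fibre groups.

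\begin{lemma}\label{block}
$\widetilde B$ is acyclic, and $\pi_1(\widetilde B)$ is normally generated by the fibre groups over $\Gamma$.
\end{lemma}

\begin{proof}
Extend the identity of $\partial Z_i$ to a map $Z_i\to D^2\times\TT$ over $\TT$. By Lemma \ref{tori}(b) it is an isomorphism on $\Lambda$-homology. Hence the closure of $\widetilde Y\setminus\widetilde B$ has the homology of $W\setminus\Int D$, and the inclusion of $\partial\widetilde B$ in it is a homology isomorphism. As $\widetilde Y$ is contractible, $\widetilde B$ is acyclic.

By van Kampen's theorem, $\pi_1(\widetilde B)$ is normally generated by $\pi_1(\partial\widetilde B)$. The quotient of the latter group by the fibre groups is $\pi_1(\partial D\times\RR)=1$.
\end{proof}

\subsection{Cables}

The fibre groups die in $Y$ because of the cone points on the axis. We now build a periodic piece which carries the axis along a sheet.

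\begin{lemma}\label{head}
There are disjoint compact polyhedral homology $n$-manifolds $E_i\subset B$ such that $E_i$ meets $\bigcup_jZ_j\times\Delta_j$ exactly in $\Phi_i\subset\partial E_i$, and meets $C_{1/16}\times\TT$ exactly in $C_{1/16}\times J_i$ for an arc $J_i$. Drop the index and write $\partial_+E$ for the closure of $\partial E\setminus\Phi$. There is an embedding $\varphi\colon E\to E\setminus\partial_+E$ such that:
\begin{itemize}
\item[(a)] $\pi_1(\partial_+E)\cong\pi_1(E)\cong\pi_1(\TT)$, and $\varphi$ induces the identity on this group;
\item[(b)] $\varphi^{-1}(\Phi)=\Phi$, and $\varphi|_\Phi$ is the unit translation on an open collar $\partial\Phi\times[0,\infty)$ and the identity elsewhere;
\item[(c)] on $C_{1/16}\times J$ the map $\varphi$ is the product of the identity with the increasing affine map of $J$ onto its middle third, and no other point is mapped into $C_{1/16}\times J$;
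\item[(d)] $\varphi$ induces zero on $H_*(E,\Phi;\Lambda)$ and on $H^*(E,\Phi;\Lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $E'$ be the union of an exterior collar of $\Phi$, the set $O=C_{1/8}\times J$, and a $1$-handle in $\Omega$ joining them. The fundamental group of $E'$ minus the axis is $\pi_1(Z)*G$. It maps onto the finitely presented group $\pi_1(\Omega)=G\times\ZZ$.

Represent finitely many normal generators of the kernel, say $k$ of them, by circles on $\partial E'\setminus\Phi$. By general position they bound disjoint embedded discs in $\Omega\cap\{s\geq\frac18\}$, outside $E'$. Let $E$ be the union of $E'$ and the corresponding $2$-handles. By general position again, the $E_i$ can be taken disjoint.

The complement of the axis in $E$ has fundamental group $G\times\ZZ$, so $\pi_1(E)=\ZZ$. Seen from $\partial_+E$, the space $E$ is built from handles of index $n-2$ and $n-1$ and from $O$. The set $O$ is the cone on the suspension of $H$, which is simply connected. Thus $\pi_1(\partial_+E)\cong\pi_1(E)$. Since $\Phi\subset E'$ is a homotopy equivalence, the chain complex of $(E,\Phi)$ over $\Lambda$ is equivalent to $\Lambda^k$ in degree two, with the $2$-handles as a basis.

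Pushing along a collar of $\partial_+E$ gives an embedding $\varphi_0$ satisfying (a), (b) and (c). We change it on the $2$-handles.

Let $E''$ be the closure of the complement in $E$ of $\varphi_0(E')\cup(C_{1/16}\times J)$. It is a spin manifold. Up to homotopy it is the connected sum $\Phi\mathbin{\#}(H\times I)$ with $k$ two-cells attached, and its fundamental group is $G\times\ZZ$. The infinite cyclic covering of the connected sum has $H_1=0$. Therefore $H_2(\widetilde{E''})\to\Lambda^k$ is onto. Since $\pi_1(\widetilde{E''})=G$ and $H_2(G)=0$, every class in $H_2(\widetilde{E''})$ is spherical.

To the image under $\varphi_0$ of the $j$-th core, add a sphere in $E''$ which maps to minus the $j$-th basis vector. As $n\geq5$, the new cores can be taken embedded and disjoint. As $E''$ is spin, the framings of their boundaries extend over them. Use them to re-embed the $2$-handles. The resulting embedding $\varphi$ induces zero on $\Lambda^k$, which gives (d).
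\end{proof}

Let $P$ be the closure of $E\setminus\varphi(E)$. For every integer $\ell\geq1$,
\begin{equation}\label{cable}
E=P\cup\varphi P\cup\dots\cup\varphi^{\ell-1}P\cup\varphi^\ell E .
\end{equation}
We regard the right-hand side as a chain of $\ell$ copies of $P$ and one copy of $E$, all of unit size, and call it a cable of length $\ell$.

By (b), its boundary is identified with that of the straight piece $E\cup_\Phi(\Phi\times[0,\ell])$. Absorb $\Phi\times[0,\ell]$ in a collar of $\Phi$ in $E$. This gives a homeomorphism between the straight piece and the cable, which is the identity on the boundary and on $C_{1/16}\times J$.

There are three infinite cables:
\[
E^+=\dots\cup P\cup P\cup E,\qquad E^0=\dots\cup P\cup P\cup\dots,\qquad E^-=P\cup P\cup\dots .
\]
They have the same boundaries as the straight pieces $\Phi\times(-\infty,0]$, $\Phi\times\RR$ and $E\cup(\Phi\times[0,\infty))$, respectively.

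\begin{lemma}\label{infinite}
Each infinite cable has fundamental group $\ZZ$. It receives a map from the corresponding straight piece which is the identity on the boundary and an isomorphism on $\Lambda$-homology.
\end{lemma}

\begin{proof}
By Lemma \ref{head}(a) and van Kampen's theorem, $\pi_1(P)=\ZZ$ and both ends of $P$ induce isomorphisms. This proves the first statement.

The space $E^+$ is the direct limit of $E$ under $\varphi$. By (d) and the acyclicity of $\widetilde\Phi$, the space $\widetilde{E^+}$ is acyclic.

Let $E_\infty=\bigcap_j\varphi^jE$. Then $E^-=E\setminus E_\infty$ and $E^0=E^+\setminus E_\infty$. By excision, duality and (d),
\[
H_*(E^+,E^0;\Lambda)=H_*(E,E^-;\Lambda)=\varinjlim H^{n-*}(\varphi^jE,\varphi^j\Phi;\Lambda)=0 .
\]
So $E^+$ and $E^0$ are homotopy equivalent to $\TT$. The required maps to them therefore exist, and they are homology isomorphisms because $\widetilde\Phi$ is acyclic.

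The inclusion $E^-\subset E\subset E\cup(\Phi\times[0,\infty))$ is a homotopy equivalence. On the boundary it is homotopic to the given identification. Deform it accordingly and take a homotopy inverse relative to the boundary.
\end{proof}

\section{Tubes of bounded geometry}\label{tubes}

Identify $D$ with the unit ball, so that $S\times D^2$ is radial near $\partial D$. Put
\[
K=S\cup(\text{the cone on }\Gamma\text{ in }D).
\]
Give $\Int W$ the metric $g_W$ induced by a smooth embedding in a Euclidean space which is isometric on $D$, and let $g=g_W+dt^2$.

For a large integer $M$, let $W_M$ be $W$ with the metric $M^2g_W$, and let $Q_M$ be $T$ with the metric $M^2g$. Thus $Q_M=W_M\times\RR/M\ZZ$. In this section all constants are independent of $M$.

We say that embeddings have bounded geometry if they and their local inverses have uniformly bounded derivatives of every order, and if they extend as such embeddings to domains thicker by a definite amount.

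\subsection{The models and their limits}

Let $D_M$ be the unit ball of $W_M$ around the vertex of $K$, and let $S_M=K\setminus\Int D_M$. Extend the tubular neighbourhood of $S$ radially over the cone, and shrink its fibres to unit size in $W_M$. This gives a tubular neighbourhood $S_M\times D^2$ of bounded geometry, which on $\partial D_M$ is the original $\Gamma\times D^2$.

A radial stretch and a rescaling of the fibres identify this configuration with that of Lemma \ref{sheets}. So \eqref{dec} holds with $D_M$ and $S_M$ in place of $D$ and $S$, and with the same $B$. We now regard $S_M$ as a part of $\bigcup\Delta_i$.

We need tubes $\delta_i\times[0,\ell_i]\subset\Delta_i$, with $\ell_i$ an integer, which start at $\delta_i\subset\partial\Delta_i$ and satisfy the following conditions.
\begin{itemize}
\item They cross $\Gamma$ at integer parameters. Outside $S_M$ they do not depend on $M$, up to integer shifts of the parameter.
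\item In $S_M$ they have bounded geometry.
\item Every point of $S_M$ is at bounded distance, in $S_M$, from a tube.
\end{itemize}
To construct them, fix an arc in $\Delta_i$ which starts at $\delta_i$, is transverse to $\Gamma$, meets every sheet in $\Delta_i$, and ends outside $S$. Prolong its pieces radially in $S_M$.

Triangulate $S_M$ by simplices of about unit size and bounded shape, with these pieces in the $1$-skeleton. Join the vertices outside a unit collar of $\Gamma$ to the arcs by a forest in the $1$-skeleton, each tree meeting the arcs only at its root. Thicken each tree to a thin two-dimensional ribbon, and let the arc make a detour along the boundary of the ribbon. Finally round the corners, and thicken the arc using a normal frame that agrees with the given one on $\Gamma$. These operations are local, so they can be done with uniform bounds. Comparing volumes, we get $\ell_i\leq cM^{m-2}$.

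The union of $E_i$ and $Z_i\times\delta_i\times[0,\ell_i]$ is a straight piece. Replace it by the cable \eqref{cable}, and call the resulting space $Y_M$. It is homeomorphic to $Y$, by a homeomorphism which is the identity on the boundary and on $C_{1/16}\times\TT$.

There is a map
\[
f\colon Y_M\to W_M\times\TT .
\]
It is the identity on the first term of \eqref{dec}. Over the sheets, away from the tubes, it is given by the maps $Z_i\to D^2\times\TT$. The remaining pieces are the copies of $P$ over $S_M$ and the modified block $B$. Their targets are products of a ball with $\TT$, so $f$ extends over them. We choose these extensions once and for all, periodically along the cables. Outside a bounded neighbourhood of $K\times\TT$, the map $f$ is a homeomorphism.

Choose base points in $K$ and let $M\to\infty$. In normal coordinates, a subsequence of the data (ball, sheets, tubular neighbourhoods and tubes) converges smoothly on compact subsets of $\RR^m$. The limit of $K$ is a linear subspace or a cone on $\Gamma$. Applying the same recipe to the limit data, we get a space $Y_\infty$ and a proper map $f\colon\widetilde Y_\infty\to\RR^n$. We call these spaces limits. Every sequence of limits, with base points on the limit of $K$, subconverges to a limit.

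Suppose that two sets of data are close enough on a large ball. By isotopy extension, on a slightly smaller ball they are matched by a diffeomorphism close to the identity. Such a matching induces a homeomorphism between the corresponding parts of the spaces $Y_M$ or $Y_\infty$, which commutes with $f$. In particular every limit is a manifold.

\begin{lemma}\label{contractible}
For every limit, $\widetilde Y_\infty$ is contractible.
\end{lemma}

\begin{proof}
Let $Y_\infty'$ be the same space with straight pieces in place of cables. It is homotopy equivalent to some $Z_i$ if the limit of $K$ is linear, and to $B$ otherwise. By Lemmas \ref{tori} and \ref{block}, $\widetilde{Y'_\infty}$ is acyclic, and its fundamental group is normally generated by the fibre groups over the limit sheets.

Replacing a finite straight piece by a cable changes nothing. By Lemma \ref{infinite} and the Mayer--Vietoris sequence, replacing the infinite ones does not change the homology of the covering. By van Kampen's theorem, it divides the fundamental group of the covering by the fibre groups along the tubes. Every limit sheet meets a tube, so all fibre groups are killed. Thus $\widetilde Y_\infty$ is acyclic and simply connected.
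\end{proof}

\begin{lemma}\label{local}
Let $0<\eta<1$. If $R$ is large enough, then for every limit there is a homeomorphism $\widetilde Y_\infty\to\RR^n$ which is $\eta R$-close to $f$ over the ball $B(0,20R)$.
\end{lemma}

\begin{proof}
For every $a$ there is $a'$ such that, in every limit, the preimage of any $a$-ball contracts in the preimage of the concentric $a'$-ball. Otherwise a sequence of counterexamples would subconverge to a limit in which some compact set does not contract, against Lemma \ref{contractible}.

The map $f$ has degree one, so it is onto. Induction over skeleta now shows that $f$ is a proper homotopy equivalence whose homotopies have tracks of diameter at most $c$ in $\RR^n$. The constant $c$ is the same for all limits.

Apply Theorem \ref{cf} to a cover by sets of diameter $\eta$, and let $\mathcal V$ be the resulting cover. If $R$ is large, there is a radial homeomorphism $\rho$ of $\RR^n$ which equals $x\mapsto x/R$ on $B(0,30R)$ and makes all sets of diameter $c$ $\mathcal V$-small. Approximate $\rho f$ by a homeomorphism and compose with $\rho^{-1}$.
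\end{proof}

\subsection{Uniform homeomorphisms}

Let $\widehat Y_M$ be the $M$-fold cyclic covering of $Y_M$, so that $f$ lifts to $f\colon\widehat Y_M\to Q_M$. Consider a family of open embeddings of parts of the spaces $\widehat Y_M$ in $Q_M$, at bounded distance from $f$. We call the family uniform if the following holds: whenever the pointed data converge, a subsequence of the embeddings, read through the matchings, converges locally uniformly to an embedding.

\begin{proposition}\label{uniform}
For large $M$ there is a uniform family of homeomorphisms $v_M\colon\widehat Y_M\to Q_M$, at bounded distance from $f$ and equal to $f$ near the boundary.
\end{proposition}

\begin{proof}
We will fix $\eta$ depending only on $n$, then $R$ by Lemma \ref{local}, and then take $M$ large.

Let $\{x_a\}$ be a maximal $R$-separated subset of $K\times\TT\subset Q_M$. Colour it with $p=p(n)$ colours, so that points of the same colour are at least $20R$ apart. By compactness, finitely many limits suffice to match the data on all the balls $B(x_a,10R)$, by maps as close to isometries as we wish. Choose one homeomorphism from Lemma \ref{local} for each of these limits. We get a uniform family of open embeddings $v_a$, defined over $B(x_a,10R)$ and $2\eta R$-close to $f$.

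We glue them one colour at a time. Put $\varepsilon=1/(100p)$. Start with $v=f$ over the set $O$ of points at distance more than $R/10$ from $K\times\TT$. Suppose inductively that $v$ is an open embedding over an open set $O$, whose distance from $f$ is a small multiple of $R$. Let $x_a$ have the next colour.

Put $O_a=O\cap B(x_a,5R)$. The map $u=vv_a^{-1}$ is defined and close to the inclusion at the points of $O_a$ farther than $\varepsilon R$ from its frontier. Theorem \ref{ek} gives a homeomorphism $\hat u$, close to the identity, which equals $u$ at the points farther than $2\varepsilon R$ from the frontier. In applying the theorem we use unions of cubes from a grid in normal coordinates, whose side is a small fixed multiple of $R$. After rescaling by $R$ only finitely many configurations occur. So the required closeness, measured in units of $R$, depends only on $n$.

Shrink $O$ and the balls by $3\varepsilon R$. Then $v$ and the maps $\hat uv_a$ agree on the overlaps, and they define a single map. After a further shrinking by $\varepsilon R$ this map is injective. Indeed, two points with the same image have nearby images under $f$, so they lie in the domain of one of the embeddings being glued.

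If $\eta$ is small enough, all $p$ steps can be carried out. The total shrinking is $R/25$, so the final map is defined everywhere. It is injective and equals $f$ near the boundary, hence it is a homeomorphism.

Uniformity is preserved at each step. Given convergent data, pass to a subsequence along which the nearby centres and their matchings converge, while the colours, the chosen limits and the unions of cubes are constant. Then use the continuity of $u\mapsto\hat u$.
\end{proof}

\subsection{Smooth and Lipschitz approximation}

Fix an open set $W_1$ with $K\subset W_1\Subset\Int W$. By Theorem \ref{sull}, $T$ has a Lipschitz structure which agrees with the smooth product structures near $\overline W_1\times\TT$ and on a collar $H\times I\times\TT$ of the boundary. Fix a length metric in this Lipschitz class, and lift it to every $T_N$. For $N\geq2$ consider the Lipschitz manifold
\[
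T^{(N)}=\big(H\times[\tfrac1N,1]\times\TT\big)\cup T_N,\qquad (x,\tfrac1N,t)\sim(x,Nt).
\]

\begin{proposition}\label{core}
There is a constant $L_0$ with the following property. For every large $M$ there are an integer $2\leq N\leq L_0M^{n-2}$ and a bi-Lipschitz homeomorphism $\xi\colon T^{(N)}\to T$, equal to the identity on the boundary, such that:
\begin{itemize}
\item[(a)] each set $\xi(W\times[k,k+1])$ lies in a ball of $Q_M$ of radius $L_0$ centred on $K\times\TT$;
\item[(b)] $\xi$ is smooth on $W_1\times\RR/N\ZZ$, and there $|D\xi|$, $|(D\xi)^{-1}|$ and $|\nabla D\xi|$ are at most $L_0$, for the metric $g$ on the source and $M^2g$ on the target.
\end{itemize}
\end{proposition}

The global bi-Lipschitz constant of $\xi$ is allowed to depend on $M$.

\begin{proof}
By Lemma \ref{head}(c), the tube $C_{1/16}\times\TT\subset Y_M$ crosses each copy of $P$ twice, and it has a bounded number of other segments. Parametrize each segment by $C\times[0,1]$ in the obvious way. The tube of $\widehat Y_M$ is then parametrized by $C\times\RR/N\ZZ$, with $M\leq N\leq cM^{m-2}M=cM^{n-2}$.

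In $\widehat Y_M\cong C\times\RR/M\ZZ$ this parametrization has the form $(x,s,t)\mapsto(x,s/16,\tau(t))$, where $\tau$ is an orientation preserving homeomorphism of circles. Since $\tau$ is isotopic to the linear map, a lift of $\theta$ identifies $\widehat Y_M$ with $T^{(N)}$.

So Proposition \ref{uniform} gives a homeomorphism $\xi\colon T^{(N)}\to T$ which is the identity on the boundary and satisfies (a). In normal coordinates, the restrictions of $\xi$ to the sets $W\times[k-2,k+2]$, for all $k$ and $M$, lie in a compact set of embeddings.

We now smooth $\xi$. Choose open sets $W_1\Subset W_2\Subset W_3\Subset W_4\Subset\Int W$ such that a neighbourhood of $\overline W_2$ is null-homotopic in $W_3$. Theorem \ref{ks} has two consequences.
\begin{itemize}
\item[(i)] An embedding of $\Int W\times(a,b)$ in $\RR^n$ is a limit of smooth embeddings.
\item[(ii)] An embedding of $W_3\times(a,b)$ which is smooth near both ends can be approximated near $\overline W_2\times(a,b)$, relative to the ends, by smooth embeddings.
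\end{itemize}
For (ii), note that the obstruction is a map from $W_3$ to the connected loop space of $\mathrm{Top}/\mathrm{O}$. It is null-homotopic near $\overline W_2$.

Fix a small $\eta>0$. By (i) and compactness, choose smooth embeddings $\zeta_k$ of $W_4\times[k-\frac14,k+\frac14]$ which are very close to $\xi$ and which, in normal coordinates, come from a finite list. By Theorem \ref{ek}, a change of less than $\eta/2$ makes $\xi$ equal to $\zeta_k$ on $W_3\times[k-\frac15,k+\frac15]$. Then (ii) gives a smooth embedding of $\overline W_2\times[k-\frac16,k+\frac76]$ which is $\eta$-close to $\xi$. It equals $\zeta_k$ where $|t-k|\leq\frac16$, and $\zeta_{k+1}$ where $|t-k-1|\leq\frac16$.

These interpolations can be chosen with uniform bounds. Indeed, the triples $(\xi,\zeta_k,\zeta_{k+1})$ form a precompact set for the topology $C^0\times C^\infty\times C^\infty$. An interpolation chosen for one triple in the closure also serves for all nearby triples, after a $C^2$-small correction by cut-off functions. So finitely many interpolations suffice.

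Together they define a smooth map $\zeta$ on $W_2\times\RR/N\ZZ$ which is $\eta$-close to $\xi$ and has the bounds in (b). For small $\eta$, compactness shows that $\xi^{-1}\zeta$ is defined and uniformly close to the inclusion. It is injective on each of the overlapping pieces above, hence it is an embedding. Apply Theorem \ref{ek} near the integer slices, and then in its relative form between them. We get a homeomorphism of $T_N$ which is the identity near the boundary, moves points by at most $1$, and equals $\xi^{-1}\zeta$ near $\overline W_1\times\RR/N\ZZ$. Composing $\xi$ with it, we obtain (b) and keep (a), with a larger constant.

Finally, make $\xi$ preserve the boundary collars. By Theorem \ref{sull}, approximate it by a bi-Lipschitz homeomorphism, without changing it near the boundary or on $\overline W_1\times\RR/N\ZZ$.
\end{proof}

\section{Stability of the distortion}\label{stability}

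We represent a smooth conformal structure on $W_1\times\RR/k\ZZ$ by the metric $\sigma$ in its class that has the same volume form as $g$. Its dilatation at a point is the ratio of the largest to the smallest $\sigma$-length of a $g$-unit vector. We call $\sigma$ $L$-regular if its dilatation and $|\nabla\sigma|_g$ are everywhere at most $L$.

\begin{lemma}\label{nash}
For every $L$ there is a constant $A$ with the following property. Let $k\geq1$, and let $\sigma$ be $L$-regular on $W_1\times\RR/k\ZZ$. Then there is a compactly supported diffeomorphism $\Psi$ of $W_1\times\RR/k\ZZ$ such that:
\begin{itemize}
\item[(a)] $\Psi$ moves points by at most $1$, and $|D\Psi^{\pm1}|\leq A$;
\item[(b)] $\Psi^*\sigma$ is $A$-regular, and it has dilatation at most $3$ within distance $1/A$ of $K\times\RR/k\ZZ$.
\end{itemize}
\end{lemma}

\begin{proof}
Near $K\times\RR/k\ZZ$, replace $\sigma$ by a mollification within a factor $1.01$ of it. All derivatives of the mollification are bounded in terms of $L$. It suffices to achieve dilatation at most $2$ along $K\times\RR/k\ZZ$ for this metric, by a diffeomorphism whose derivatives, and those of its inverse, are bounded in terms of $L$. Statement (b) then follows for the original $\sigma$.

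We use twice the following remark. Along a submanifold of bounded geometry, let $\mathcal A$ be a field of automorphisms of the ambient tangent bundle. Suppose that $\mathcal A$ is the identity on the tangent spaces of the submanifold, and is triangular with positive diagonal in a given normal frame. Then $\mathcal A$ is the differential of a diffeomorphism which fixes the submanifold and is supported near it. To see this, differentiate the path of automorphisms $(1-s)I+s\mathcal A$, and integrate the resulting fibrewise linear vector field after cutting it off. The bounds on the diffeomorphism depend only on those of the data.

\emph{The central circle.} Along $\{0\}\times\RR/k\ZZ$, the Gram--Schmidt process gives such a field with $\mathcal A^*\sigma=\sigma(\partial_t,\partial_t)\,g$. Pull back $\sigma$ by the corresponding diffeomorphism. Fix a small $\varepsilon>0$. The dilatation is now at most $1+\varepsilon$ within some distance $4\rho$ of the circle, where $\rho$ depends only on $L$ and $\varepsilon$.

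\emph{The tangent directions.} Let $\mathcal S$ be the part of $K\times\RR/k\ZZ$ at distance at least $\rho/2$ from the central circle. It is a framed submanifold of codimension two. Let $\chi$ be a cut-off function which is $0$ at distance at most $3\rho$ from the circle and $1$ at distance at least $4\rho$.

Write $g=\sum_id\phi_i^2$, where the $\phi_i$ are $t$ and the coordinates of the embedding that defines $g_W$. For an embedding $\iota$ of $\mathcal S$ with a $\sigma$-orthonormal normal frame $\nu_1,\nu_2$, put
\[
\iota'=\exp_\iota\Big(\frac{b\chi}{\mu}\big(\cos(\mu\phi_i)\,\nu_1+\sin(\mu\phi_i)\,\nu_2\big)\Big),\qquad \mu\in2\pi\mathbb N .
\]
Up to $O(1/\mu)$, the differential of $\iota'$ is $d\iota$ plus $b\chi\,d\phi_i$ times a unit normal vector. Hence
\[
\iota'^*\sigma=\iota^*\sigma+b^2\chi^2d\phi_i^2+O(1/\mu).
\]
For large $\mu$, the map $\iota'$ is the graph of a small normal section. So it is obtained from $\iota$ by an ambient diffeomorphism.

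Choose $b$ large in terms of $L$. Starting from the inclusion, apply this operation once for each $i$, with successively larger $\mu$. The induced metric becomes as close as we wish to $\sigma|_{\mathcal S}+b^2\chi^2g|_{\mathcal S}$. Its dilatation is therefore at most $1+2\varepsilon$. Where $\chi=1$ this holds because $b$ is large, and elsewhere it holds by the first step. All choices depend only on $L$. Pull back $\sigma$ again. Nothing has changed within distance $2\rho$ of the circle.

\emph{The normal directions.} Along $\mathcal S$, Gram--Schmidt gives a field $\mathcal A$ such that the $g$-normal plane is orthogonal to $\mathcal S$ for $\mathcal A^*\sigma$, and carries the metric $\sigma(\partial_t,\partial_t)\,g$. Within distance $2\rho$ of the circle we have $\mathcal A=I+O(\varepsilon)$. Interpolate it linearly to $I$ between the distances $2\rho$ and $\rho$, and apply the remark. The dilatation is now $1+O(\varepsilon)$ along all of $K\times\RR/k\ZZ$.
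\end{proof}

The embedding $\xi\colon T_N\to T$ lifts to an embedding $T_{Nk}\to T_k$ for every $k$. In the next statement the lift is also denoted by $\xi$.

\begin{corollary}\label{stable}
Let $L$ be large enough in terms of $L_0$, and let $M$ be large enough in terms of $L$. If $\sigma$ is $L$-regular on $W_1\times\RR/k\ZZ$, then $\xi^*\Psi^*\sigma$ is $L$-regular on $W_1\times\RR/Nk\ZZ$.
\end{corollary}

\begin{proof}
For large $M$, Proposition \ref{core}(a) places $\xi(T_{Nk})$ in the region where $\Psi^*\sigma$ has dilatation at most $3$. Measured with respect to $M^2g$, the gradient of this structure is at most $A/M\leq1$. By Proposition \ref{core}(b), its pull-back is regular with a constant depending only on $L_0$ and $n$.
\end{proof}

\section{Mapping the double suspension to the sphere}\label{mapping}

\begin{theorem}\label{main}
Let $H$ be a PL homology sphere of dimension $n-2\geq3$, and let $X$ be its double suspension with a polyhedral metric. For every $0<\alpha<1/(n-2)$ there is a quasisymmetric homeomorphism $h\colon X\to S^n$ which is H\"older continuous with exponent $\alpha$.
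\end{theorem}

\begin{proof}
The Lipschitz manifold $(H\times D^2)\cup T$ is homeomorphic to $S^n$, and $\Int W\times\TT$ is homotopy equivalent to a circle. By Theorems \ref{ks} and \ref{sull}, there is a bi-Lipschitz homeomorphism
\[
e_0\colon(H\times D^2)\cup T\to S^n
\]
which is a diffeomorphism near $\overline W_1\times\TT$. By stereographic projection we regard $e_0(T)$ as a compact subset of $\RR^n$.

Choose $L$ as in Corollary \ref{stable}, and so large that the conformal structure induced by $e_0$ is $L$-regular. This determines $A$. Next choose $M$ as in that corollary, and so large that
\[
q:=AL_0/M\leq N^{-\alpha}\quad\text{and}\quad q\leq 1/100 .
\]
This is possible because $N\leq L_0M^{n-2}$ and $\alpha(n-2)<1$. From now on $M$, $N$ and $\xi$ are fixed. Constants $c$ may depend on them, but not on the index $j$ below.

\emph{The nested tubes.} Let $\xi_j$ be the lift of $\xi$ to the $N^j$-fold coverings which is the identity on the boundary. Define embeddings $e_j\colon T_{N^j}\to\RR^n$ by
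\[
e_{j+1}=e_j\circ\Psi_j\circ\xi_j|_{T_{N^{j+1}}} .
\]
Here $\Psi_j$ is given by Lemma \ref{nash} for the structure induced by $e_j$, and it is extended by the identity. By Corollary \ref{stable}, all these structures are $L$-regular. The maps $\Psi_j\xi_j$ are bi-Lipschitz with a constant independent of $j$.

On $W_1\times\RR/N^j\ZZ$ the chain rule gives $|De_j|\leq cq^j$. Since $\xi_j$ maps all of $T_{N^{j+1}}$ into this set,
\begin{equation}\label{lip}
\operatorname{Lip}(e_j)\leq cq^j\quad\text{on }T_{N^j}.
\end{equation}

Call a set $W\times[t-1,t+1]$ a window. Its image under $\xi_j$ lies in a ball of radius $6L_0/M$ centred on $K\times\RR/N^j\ZZ$. On the much larger concentric ball of radius $1/A$, the map $e_j\Psi_j$ has dilatation at most $3$. We may assume that $A$ was taken so large that such balls are nearly Euclidean. Hence the $e_j$ are quasisymmetric on all windows, with one function $\omega$. In particular, windows at bounded distance from each other have images of comparable diameter.

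\emph{The homeomorphism.} Let $X_j=C_{N^{-j}}\times\TT\subset X$. Let $\lambda_j\colon X_j\to C\times\RR/N^j\ZZ$ be the dilation by $N^j$. Put
\[
h=e_0\ \text{ on }H\times D^2,\qquad h=e_j\Psi_j\xi_j\lambda_j\ \text{ on the shell }X_j\setminus\Int X_{j+1}.
\]
These definitions agree on the common boundaries.

Let $\theta_j$ be the lift of $\theta$. Let $h_j\colon X\to S^n$ be the homeomorphism which equals $h$ outside $X_j$ and $e_j\theta_j\lambda_j$ on $X_j$. The map $h_j^{-1}h_{j+1}$ is supported in $X_j$. After conjugation by $\lambda_j$, it is composed of $\Psi_j$ and lifts of fixed homeomorphisms. So it moves points by at most $cN^{-j}$. Summing, we get
\begin{equation}\label{move}
d\big(h_j^{-1}h_k(y),y\big)\leq cN^{-j}\qquad\text{for all }k\geq j\text{ and }y\in X.
\end{equation}
Thus the maps $h_j^{-1}$ converge uniformly. By \eqref{lip} and \eqref{move}, so do the maps $h_j$. Hence $h$ extends to a homeomorphism $X\to S^n$, and \eqref{move} holds with $h$ in place of $h_k$.

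\emph{The dilatation.} On the union of the shells of indices $j$ and $j+1$, the map $h$ is the composition of $\lambda_j$, a uniformly locally bi-Lipschitz map, and $e_j$. It is also bi-Lipschitz near $H\times D^2$. So the dilatation of $h$ is bounded off the axis.

Let $x$ be the point of the axis with coordinate $t$. Let $d_j$ be the diameter of the image under $e_j$ of the window centred at $N^jt$. The map $\Psi_j\xi_j$ sends the window centred at $N^{j+1}t$ to a set of definite diameter, at bounded distance from the window centred at $N^jt$. Therefore
\[
d_{j+1}\geq d_j/c .
\]
Suppose that $N^{-j-1}<r\leq N^{-j}$. By \eqref{move}, the set $h(\overline B(x,r))$ has diameter at most $cd_j$.

Now let $k=j+k_0$. The point $w=e_k^{-1}h(x)$ lies in $W_1\times\RR/N^k\ZZ$, at bounded distance from the window centred at $N^kt$. A ball $\mathcal B$ of fixed radius around $w$ lies in the interior of $T_{N^k}$. By quasisymmetry and invariance of domain, $e_k(\mathcal B)$ contains the ball of radius $d_k/c$ around $h(x)$. By \eqref{move}, $h^{-1}e_k(\mathcal B)$ lies within distance $cN^{-k}$ of $x$. For a suitable constant $k_0$ it therefore lies in $B(x,r)$.

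It follows that $|h(y)-h(x)|\geq d_j/c$ whenever $d(x,y)\geq r$. So the dilatation is bounded on the axis too. By Theorem \ref{hk}, $h$ is quasisymmetric.

\emph{The H\"older estimate.} Let $N^{-j-1}<d(x,y)\leq N^{-j}$ with $j\geq2$. If $x$ or $y$ lies in $X_{j-1}$, then both lie in $X_{j-2}$. In this case \eqref{lip} and \eqref{move} give $|h(x)-h(y)|\leq cq^j\leq cN^{-\alpha j}$. Otherwise a geodesic from $x$ to $y$ avoids the interior of $X_j$. There $h$ has local Lipschitz constant at most $cN^{(1-\alpha)j}$, and the same bound follows.
\end{proof}

\begin{remark}
If $G\neq1$, no exponent $\alpha>1/(n-2)$ is possible, by the argument of \cite{SS}. The image of the axis would have zero $(n-2)$-dimensional Hausdorff measure. Generic discs would then miss it, so its complement would be simply connected. But this complement is homotopy equivalent to $H$. We do not decide the case $\alpha=1/(n-2)$.
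\end{remark}

\begin{corollary}
The space $X$ is bi-H\"older equivalent to $S^n$. If $G\neq1$, the infimum of the Hausdorff dimension of the image of the suspension circle, over all quasisymmetric homeomorphisms $X\to S^n$, is $n-2$.
\end{corollary}

\begin{proof}
The inverse of $h$ is quasisymmetric, hence H\"older continuous by \cite[Chapter 11]{Hei}. The image of the axis has dimension at most $1/\alpha$, and at least $n-2$ by the remark.
\end{proof}

\begin{corollary}
Let the binary icosahedral group act on $S^5\subset\RR^4\times\RR^2$ by quaternion multiplication on $\RR^4$. There is a quasiregular map $S^5\to S^5$ whose fibres are exactly the orbits.
\end{corollary}

\begin{proof}
The orbit space is bi-Lipschitz to the double suspension of the Poincar\'e sphere. Compose the orbit map with $h$, choosing orientations suitably. The composition is continuous and at most $120$-to-one. Off the fixed circle it is locally bi-Lipschitz with bounded dilatation, so its differential lies in $L^5$. A round circle is removable for $W^{1,5}$, and the map is therefore quasiregular.
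\end{proof}

\begin{thebibliography}{99}

\bibitem{BFMW} J.~Bryant, S.~Ferry, W.~Mio and S.~Weinberger. Topology of homology manifolds. {\em Ann. of Math.}, 143:435--467, 1996.

\bibitem{Can} J.~W. Cannon. Shrinking cell-like decompositions of manifolds. Codimension three. {\em Ann. of Math.}, 110:83--112, 1979.

\bibitem{CF} T.~A. Chapman and S.~Ferry. Approximating homotopy equivalences by homeomorphisms. {\em Amer. J. Math.}, 101:583--607, 1979.

\bibitem{DE} R.~J. Daverman and R.~D. Edwards. Wild Cantor sets as approximations to codimension two manifolds. {\em Topology Appl.}, 26:207--218, 1987.

\bibitem{DT} G.~David and T.~Toro. Reifenberg flat metric spaces, snowballs, and embeddings. {\em Math. Ann.}, 315:641--710, 1999.

\bibitem{Ed} R.~D. Edwards. Suspensions of homology spheres. arXiv:math/0610573.

\bibitem{EK} R.~D. Edwards and R.~C. Kirby. Deformations of spaces of imbeddings. {\em Ann. of Math.}, 93:63--88, 1971.

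\bibitem{FQ} M.~H. Freedman and F.~Quinn. {\em Topology of 4-manifolds}. Princeton University Press, 1990.

\bibitem{FS} M.~Freedman and M.~Starbird. The geometry of the Bing involution. arXiv preprint, 2022.

\bibitem{Hei} J.~Heinonen. {\em Lectures on analysis on metric spaces}. Springer, 2001.

\bibitem{HK} J.~Heinonen and P.~Koskela. Quasiconformal maps in metric spaces with controlled geometry. {\em Acta Math.}, 181:1--61, 1998.

\bibitem{HS} J.~Heinonen and S.~Semmes. Thirty-three yes or no questions about mappings, measures, and metrics. {\em Conform. Geom. Dyn.}, 1:1--12, 1997.

\bibitem{HW} J.~Heinonen and J.-M. Wu. Quasisymmetric nonparametrization and spaces associated with the Whitehead continuum. {\em Geom. Topol.}, 14:773--798, 2010.

\bibitem{Ker} M.~A. Kervaire. Smooth homology spheres and their fundamental groups. {\em Trans. Amer. Math. Soc.}, 144:67--72, 1969.

\bibitem{KS} R.~C. Kirby and L.~C. Siebenmann. {\em Foundational essays on topological manifolds, smoothings, and triangulations}. Princeton University Press, 1977.

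\bibitem{Nash} J.~Nash. $C^1$ isometric imbeddings. {\em Ann. of Math.}, 60:383--396, 1954.

\bibitem{PW} P.~Pankka and J.-M. Wu. Geometry and quasisymmetric parametrization of Semmes spaces. {\em Rev. Mat. Iberoam.}, 30:893--960, 2014.

\bibitem{Sem1} S.~Semmes. Good metric spaces without good parameterizations. {\em Rev. Mat. Iberoamericana}, 12:187--275, 1996.

\bibitem{Sem2} S.~Semmes. Finding curves on general spaces through quantitative topology, with applications to Sobolev and Poincar\'e inequalities. {\em Selecta Math.}, 2:155--295, 1996.

\bibitem{Sie} L.~C. Siebenmann. Approximating cellular maps by homeomorphisms. {\em Topology}, 11:271--294, 1972.

\bibitem{SS} L.~Siebenmann and D.~Sullivan. On complexes that are Lipschitz manifolds. In {\em Geometric topology (Athens, Ga., 1977)}, pages 503--525. Academic Press, 1979.

\bibitem{Sul} D.~Sullivan. Hyperbolic geometry and homeomorphisms. In {\em Geometric topology (Athens, Ga., 1977)}, pages 543--555. Academic Press, 1979.

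\bibitem{TV} P.~Tukia and J.~V\"ais\"al\"a. Lipschitz and quasiconformal approximation and extension. {\em Ann. Acad. Sci. Fenn. Ser. A I Math.}, 6:303--342, 1981.

\bibitem{Z} V.~F. Zenobi. Mapping the surgery exact sequence for topological manifolds to analysis. {\em J. Topol. Anal.}, 9:329--361, 2017.

\end{thebibliography}
\end{document}
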